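\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bg}{\overline G}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hull}{Hull}

\begin{document}

\title{Specialness and $L^2$-Betti numbers of deep Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

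\begin{abstract}
Let $G$ be a virtually compact cubical, or virtually sparse special, group that is hyperbolic relative to virtually abelian subgroups. We prove that every sufficiently deep Dehn filling of $G$ is virtually compact special, and that deep fillings with bounded torsion have the same $L^2$-Betti numbers as $G$. If the peripheral subgroups are free abelian, the $L^2$-Betti numbers are preserved as soon as the filling is injective on finitely many cyclic subgroups. This removes the finite-index hypothesis from a theorem of Petrosyan and Sun and weakens its torsion hypothesis. As applications, non-uniform arithmetic lattices in $SO(n,1)$ are virtually compact special, and all sufficiently deep manifold fillings of an arithmetic hyperbolic manifold with torus cusps satisfy the Singer Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A finite-volume hyperbolic $n$-manifold with torus cusps can be closed up by attaching a solid torus to each cusp. If the curves that get killed are long, the resulting manifold is hyperbolic when $n=3$, by Thurston's theorem, and it is aspherical and Einstein when $n\geqslant4$ \cite{And,FM}.

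Osin \cite{Osin} and Groves--Manning \cite{GM08} developed an algebraic version of this operation. Given a group $G$ that is hyperbolic relative to a subgroup $H$, and given $N\lhd H$, the associated \emph{Dehn filling} is $\bg=G/\ncl N$. A statement holds for \emph{sufficiently deep} $N$ if it holds whenever $N$ avoids a certain finite subset of $H\smallsetminus\{1\}$.

Relative hyperbolicity passes to all sufficiently deep fillings. The theorems that preserve virtual specialness, namely Wise's Malnormal Special Quotient Theorem and its relative version \cite{Wise,AGM}, ask for more: $N$ must lie in a prescribed finite-index subgroup of $H$. This can exclude the most natural fillings, those of the given manifold along primitive curves. We show that the requirement is unnecessary when $H$ is virtually abelian, and we use this to compute $L^2$-Betti numbers. The statements in this introduction have one peripheral subgroup; those in the body have finitely many.

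\subsection*{$L^2$-Betti numbers of Dehn fillings}
Suppose that $H$ is virtually abelian and that $G$ is virtually compact cubical or, more generally, finitely generated and virtually sparse special. The main theorem of Petrosyan and Sun \cite[Theorems 1.1 and 6.9]{PS} provides a finite-index subgroup $K\lhd H$ such that $b^{(2)}_*(\bg)=b^{(2)}_*(G)$ for all sufficiently deep $N$ with
\[N\leqslant K\qquad\text{and}\qquad K/N\text{ torsion-free}.\]
We know of no stronger result on this question. Our main theorem is the following.

\begin{theorem}[Theorem \ref{thm:betti}]\label{thm:A}
Let $G$ be a finitely generated virtually sparse special group that is hyperbolic relative to a virtually abelian subgroup $H$.
\begin{enumerate}
\item Let $t\geqslant1$. Then $b^{(2)}_*(\bg)=b^{(2)}_*(G)$ for every sufficiently deep $N\lhd H$ such that the finite subgroups of $H/N$ have order at most $t$.
\item If $H$ is free abelian, there are finitely many cyclic subgroups of $H$ such that $b^{(2)}_*(\bg)=b^{(2)}_*(G)$ for every $N\leqslant H$ that meets each of them trivially.
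\end{enumerate}
\end{theorem}

Part (i), with $t=[H:K]$, shows that the theorem of Petrosyan and Sun holds for every finite-index subgroup $K\lhd H$, including $K=H$. Part (ii) puts no bound on torsion. For $H=\Z^2$ it allows all but finitely many slopes, each with an arbitrary cone order.

\begin{remark}
The cyclic subgroups in (ii) cannot be replaced by finite sets, and the depth in (i) has to depend on $t$. Indeed, \cite[Remark 4.20]{PS} gives an example with $H=\langle h\rangle$ and $b_1^{(2)}(G)=0$ in which $b_1^{(2)}(G/\ncl{h^n})\geqslant1/n$ for all large $n$. We do not compute the $L^2$-Betti numbers of such exceptional fillings. When $H$ is only virtually abelian, we obtain the conclusion of (ii) for those $N$ that lie in a fixed finite-index subgroup (Remark \ref{rem:va}), and we leave open whether that restriction is needed.
\end{remark}

\subsection*{Cubulations of Dehn fillings}
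Petrosyan and Sun point out that $K$ could be dispensed with if deep fillings were known to satisfy the Atiyah Conjecture \cite[Remark 1.4]{PS}. By Schreve's theorem \cite{Sch}, the next result supplies this.

\begin{theorem}[Corollary \ref{cor:special}]\label{thm:B}
Let $G$ and $H$ be as in Theorem \ref{thm:A}. For every sufficiently deep $N\lhd H$, the group $\bg$ is virtually compact special. In particular, $G$ itself is virtually compact special.
\end{theorem}

No assumption is made on $H/N$, so $\bg$ need not be hyperbolic. The theorem rests on a new cubulation of $G$.

\begin{theorem}[Theorem \ref{thm:model}]\label{thm:C}
Let $G$ and $H$ be as in Theorem \ref{thm:A}, with $H$ infinite. Then $G$ acts cocompactly on a $\mathrm{CAT}(0)$ cube complex so that the edge stabilizers are finite and the infinite vertex stabilizers are exactly the conjugates of $H$.
\end{theorem}

Such an action is relatively geometric in the sense of Einstein--Groves \cite{EG20}, who obtained relatively geometric actions for cusped hyperbolic $3$-manifolds from the surfaces of Cooper--Futer \cite{CF}. For cocompactly cubulated $G$, Groves--Manning \cite[Theorem C]{GM22} constructed a weakly relatively geometric action by adding finite-index subgroups of peripheral groups to the hyperplane stabilizers. Our hyperplane stabilizers contain no parabolic elements, and this is why the action survives every deep filling.

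\subsection*{Applications}
Whether non-uniform arithmetic hyperbolic lattices are virtually compact cubical is recorded as an open problem in \cite[\S1]{PS}. Theorem \ref{thm:B} settles it.

\begin{corollary}[Corollary \ref{cor:lattice}]
Every non-uniform arithmetic lattice in $SO(n,1)$ is virtually compact special, as are all of its sufficiently deep Dehn fillings.
\end{corollary}

In \cite[Theorem 7.11]{PS}, the Singer Conjecture is verified for equivariant fillings of a suitable finite cover of a cusped arithmetic manifold. We need neither the cover nor the equivariance. (In dimension four, a proof of the full Singer Conjecture has been announced in \cite{OAI}.)

\begin{corollary}[Corollary \ref{cor:singer}]
Let $M$ be an arithmetic hyperbolic manifold of dimension $n\geqslant3$ with torus cusps. After excluding finitely many slopes on each cusp, every manifold filling of $M$ satisfies the Singer Conjecture and has residually finite fundamental group.
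\end{corollary}

We also extend the virtual fibering criterion of \cite{PS} to all the fillings in Theorem \ref{thm:A} (Corollary \ref{cor:fiber}).

\subsection*{Our approach}
There are three steps.

\begin{enumerate}[label=\arabic*)]
\item We select hyperplanes at random in a finite cover of a special cube complex. The degree of the cover is polynomial in the size of its cusps. As a result, the selected family can cut every parabolic element while only boundedly many of its members meet any ball of a prescribed large radius. The components of its union are then quasiconvex, and they give splittings over subgroups without parabolics. This proves Theorem \ref{thm:C}. The idea of removing parabolics by crossing surfaces of different slopes is due, in dimension three, to Masters--Zhang \cite{MZ} and Baker--Cooper \cite{BC}.

\item By Theorem \ref{thm:C} and \cite{GM23}, deep fillings with virtually cyclic peripheral subgroups are virtually compact special. We lift walls from these fillings, one for each coordinate direction of a cusp, and obtain a proper cocompact cubulation. This proves Theorem \ref{thm:B}. Cooper--Futer \cite{CF} obtain cocompactness in dimension three by a similar control of cusp directions.

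\item Theorem \ref{thm:A}(i) then follows by the method of \cite{PS}, which combines L\"uck approximation with the Atiyah Conjecture. In (ii) the denominators allowed by the Atiyah Conjecture are unbounded. We get around this by passing to a quotient of $\bg$ in which the new torsion is central, and by treating one central character at a time.
\end{enumerate}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the results that we quote, and Section \ref{sec:walls} gives a cocompactness criterion. The three steps occupy Sections \ref{sec:model}, \ref{sec:special} and \ref{sec:betti}. The applications are in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Relatively hyperbolic groups}
From now on, $G$ is a finitely generated group that is hyperbolic relative to a finite family $\{H_i\}$ of virtually abelian subgroups. We always discard finite peripheral subgroups, whose deep normal subgroups are trivial. Finite-index subgroups carry the induced peripheral structure. The conjugates of the $H_i$ are the \emph{maximal parabolic} subgroups. An element of infinite order is \emph{parabolic} if it lies in one of them, and \emph{loxodromic} otherwise. A subgroup without loxodromic elements is finite or lies in a maximal parabolic subgroup.

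The \emph{cusped space} of $G$ \cite{GM08} is a locally finite graph with $\delta$-slim triangles, for some integer $\delta\geqslant1$. It consists of a Cayley graph of $G$, at depth $0$, and a combinatorial horoball on each coset $gH_i$. For $P=gH_ig^{-1}$, let $B_P(t)$ be the part of this horoball of depth at least $t$. It is convex for all large $t$ \cite[Lemma 3.26]{GM08}. For $\Sigma\subset G$, let $\hull(\Sigma)$ be the union of all geodesics of the cusped space with endpoints in $\Sigma$. This set is $2\delta$-quasiconvex.

A set is \emph{$S$-finite} if it is a non-empty finite union of orbits of the group $S$. A subgroup $S\leqslant G$ is \emph{relatively quasiconvex} if the following holds for some, equivalently every, $S$-finite $\Sigma\subset G$ and $t\geqslant0$:
\begin{equation}\label{eq:qc}
\text{the points of $\hull(\Sigma)$ of depth at most $t$ lie at bounded distance from $\Sigma$.}
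\end{equation}
We refer to Hruska \cite{Hru} for this and for two further facts. The intersection of two relatively quasiconvex subgroups is relatively quasiconvex. Since all subgroups of the $H_i$ are finitely generated and undistorted, a subgroup of $G$ is relatively quasiconvex if and only if it is finitely generated and undistorted. The next lemma is also standard.

\begin{lemma}\label{lem:cusp}
Let $S$ be relatively quasiconvex and let $\Sigma\subset G$ be $S$-finite. There is $c\geqslant 1$ such that, for every maximal parabolic $P$, if $\hull(\Sigma)$ meets $B_P(c)$ then $S\cap P$ is infinite. If $S\cap P$ is infinite, then $\hull(\Sigma)$ contains a geodesic ray from each point of $\Sigma$ to the fixed point of $P$, and so it meets every $B_P(t)$.
\end{lemma}

\begin{proof}
Let $\Sigma'\subset G$ be a bounded neighbourhood of $\Sigma$ containing $\hull(\Sigma)\cap G$. It is $S$-finite. Hence it meets only finitely many $S$-orbits of cosets $gH_i$, and each non-empty set $\Sigma'\cap gH_i$ is $(S\cap gH_ig^{-1})$-finite. So those of these sets that are finite have bounded diameter. A geodesic with endpoints in $\Sigma$ that reaches depth $c$ above $gH_i$ contains two points of $\Sigma'\cap gH_i$ at distance at least $2c$. This proves the first claim. For the second, take a limit of geodesics $[x,h_nx]$ with $h_n\in S\cap P$ distinct.
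\end{proof}

\subsection{Dehn filling}
For a family $N=\{N_i\lhd H_i\}$, let $\Lambda_N$ be the normal closure of $\bigcup N_i$ in $G$, and let $G_N=G/\Lambda_N$.

\begin{theorem}[\cite{Osin,GM08,Sun}]\label{thm:fill}
Fix a finite set $\mathcal S\subset G\smallsetminus\{1\}$. For all sufficiently deep $N$:
\begin{enumerate}
\item $\Lambda_N\cap\mathcal S=\emptyset$, $\Lambda_N\cap H_i=N_i$, and $G_N$ is hyperbolic relative to $\{H_i/N_i\}$;
\item (Cohen--Lyndon property) there are left transversals $T_i$ of $H_i\Lambda_N$ in $G$ such that $\Lambda_N$ is the free product of the groups $tN_it^{-1}$, over all $i$ and all $t\in T_i$.
\end{enumerate}
\end{theorem}

\subsection{Special cube complexes}
A group is \emph{compact cubical} if it is the fundamental group of a compact non-positively curved cube complex. It is \emph{compact special} if the complex can be chosen so that its hyperplanes are embedded and two-sided and do not self-osculate or inter-osculate. Such a complex has a local isometry to the Salvetti complex of a finitely generated right-angled Artin group \cite{HW}. Right-angled Artin groups, and hence compact special groups, are residually torsion-free nilpotent \cite{DK}.

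\begin{theorem}\label{thm:cubes}
The following hold.
\begin{enumerate}
\item \textup{(\cite{Rey}, \cite[Theorem A]{GM22})} If $G$ is compact cubical, it is virtually compact special.
\item \textup{(\cite{Agol}, \cite[Theorem D]{GM23})} A hyperbolic group that acts cocompactly on a $\mathrm{CAT}(0)$ cube complex with quasiconvex, virtually compact special cell stabilizers is virtually compact special.
\item \textup{(\cite{HW,Min})} In a virtually compact special hyperbolic group, quasiconvex subgroups and products of two of them are closed in the profinite topology.
\item \textup{(\cite[Theorem 7.54]{Wise}, in the form \cite[Lemma 6.7]{PS})} If $G$ is virtually sparse special, it has a finite-index subgroup $G_0$ with free abelian peripheral subgroups $K_j$, and there are finitely generated free abelian groups $K_j'\geqslant K_j$, such that amalgamating each $K'_j$ to $G_0$ along $K_j$ gives a compact cubical group.
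\end{enumerate}
\end{theorem}

Sparse special groups are defined in \cite[Definition 6.3]{PS}, and (iv) is all that we use about them. If $G$ is virtually compact cubical, it is virtually sparse special \cite[Proposition 4.12 and Remark 6.4]{PS}.

Let a group act freely on a $\mathrm{CAT}(0)$ cube complex with special quotient. A hyperplane $W$ \emph{cuts} an element $g$ if its half-spaces can be labelled $W^\pm$ so that, for every vertex $x$, we have $g^{n}x\in W^+$ and $g^{-n}x\in W^-$ for all large $n$. Every $g\neq1$ translates along a combinatorial geodesic, its \emph{axis} \cite{Hag}. Each hyperplane $W$ crossing the axis cuts $g$. Indeed, the hyperplanes $g^nW$ are distinct, so only finitely many of them separate $x$ from a given vertex of the axis.

\subsection{Von Neumann rank}
For a finite matrix $A$ over $\mathbb C\Gamma$ and a quotient $Q$ of $\Gamma$, we write $\rk_QA$ for the von Neumann rank of the image of $A$ over $\mathbb CQ$; see \cite{Luck}.

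\begin{theorem}\label{thm:rank}
Let $\Gamma$ be virtually compact special and let $A$ be a matrix over $\overline\Q\Gamma$.
\begin{enumerate}
\item \textup{(Atiyah Conjecture, \cite{Sch}; see also \cite{Jai})} If $L$ is a common multiple of the orders of the finite subgroups of $\Gamma$, then $\rk_\Gamma A\in\frac1L\Z$.
\item \textup{(\cite{JL}, in the form \cite[Theorem 3.2]{PS})} For each $\varepsilon>0$ there is a finite set $\mathcal S\subset\Gamma\smallsetminus\{1\}$ such that $|\rk_{\Gamma/\Phi}A-\rk_\Gamma A|<\varepsilon$ for all $\Phi\lhd\Gamma$ disjoint from $\mathcal S$.
\end{enumerate}
\end{theorem}

We also need a well-known inequality. A version of it is applied to branched covers in \cite{AOS}.

\begin{lemma}\label{lem:mono}
Let $\Phi\leqslant\Gamma_1$ be normal subgroups of $\Gamma$. Suppose that $\Gamma_1$ is compact special and of finite index, and that $\Gamma/\Phi$ is residually finite. Then $\rk_\Gamma A\geqslant\rk_{\Gamma/\Phi}A$ for every matrix $A$ over $\Q\Gamma$.
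\end{lemma}

\begin{proof}
By L\"uck's Approximation Theorem \cite{Luck94} for $\Gamma/\Phi$, we may assume that $\Phi$ has finite index. Restricting scalars to $\Phi$ multiplies both ranks by the index, so we may assume $\Gamma=\Phi$. After clearing denominators and passing to a submatrix, it remains to show that a square matrix $A$ over $\Z\Gamma$ has full rank if its augmentation has non-zero determinant. Let $p$ be a prime not dividing this determinant. For each finite $p$-group quotient $Q$, the augmentation ideal of $\mathbb F_pQ$ is nilpotent. So $A$ is invertible over $\mathbb F_pQ$, and $\rk_QA$ is full. Being finitely generated and residually torsion-free nilpotent, $\Gamma$ is residually a finite $p$-group. Now apply \cite{Luck94} again.
\end{proof}

\section{Walls and cocompactness}\label{sec:walls}

A \emph{wall} $w$ is a partition of $G$ into two non-empty sets, its \emph{sides}. Let $\partial w$ be the set of endpoints of the Cayley graph edges that join the two sides. We call $w$ \emph{quasiconvex} if it is preserved by a relatively quasiconvex subgroup $S$ for which $\partial w$ is $S$-finite. Then $S$ has finite index in the stabilizer $G_w$, and each element of $G$ lies in $\partial w'$ for only finitely many translates $w'$ of $w$.

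Let $\W$ be a union of finitely many $G$-orbits of quasiconvex walls. Sageev's construction \cite{Sag,HrW} gives a \emph{dual} $\mathrm{CAT}(0)$ cube complex with a $G$-action. Its hyperplanes correspond to the walls. For a suitable vertex $y$, the combinatorial distance from $y$ to $gy$ is the number of walls separating $1$ from $g$. Two walls \emph{cross} if each side of one meets each side of the other. If pairwise crossing families have bounded size, the complex is finite-dimensional, and its maximal cubes correspond to the maximal such families.

\begin{lemma}\label{lem:pull}
Let a finite-index subgroup $G_1\leqslant G$ act on a $\mathrm{CAT}(0)$ cube complex $T$ with relatively quasiconvex hyperplane stabilizers, and let $f\colon G\to T^{(0)}$ be $G_1$-equivariant. The hyperplanes $W$ that separate two points of $f(G)$ pull back to finitely many $G_1$-orbits of quasiconvex walls $w$, and the stabilizer of $W$ has finite index in $G_w$. Each wall arises from a uniformly bounded number of hyperplanes.
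\end{lemma}

\begin{proof}
Consider the pairs $(e,W)$, where $e$ is an edge of the Cayley graph and $W$ separates the images of its endpoints. They form finitely many $G_1$-orbits, and each $e$ occurs in boundedly many of them. All the claims follow.
\end{proof}

The next criterion is a variant of the cocompactness theorems of Sageev and Hruska--Wise; see \cite{HrW}. A \emph{coordinate subgroup} of $\Z^d$ is one generated by a possibly empty subset of the standard basis.

\begin{lemma}\label{lem:cocompact}
Identify a finite-index subgroup of each $H_i$ with $\Z^{d_i}$. Suppose that $G_w\cap H_i$ is commensurable with a coordinate subgroup for all $w\in\W$ and all $i$. Then $G$ acts cocompactly on the dual cube complex.
\end{lemma}

\begin{proof}
Let $\W_0\subset\W$ be finite and pairwise crossing. It suffices to find an element of $G$ at bounded distance from $\partial w$ for every $w\in\W_0$, where ``bounded'' means independently of $\W_0$. Such families then have bounded size and form finitely many orbits.

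As $G_w$ is finitely generated, a bounded neighbourhood of $\partial w$ in the Cayley graph is connected. Suppose these neighbourhoods are disjoint for two walls $w,w'$. Then $\partial w'$ lies in one side $U$ of $w$, and $\partial w$ lies in one side $U'$ of $w'$. No edge leaves $G\smallsetminus(U\cup U')$, so this set is empty and the walls do not cross. Hence the sets $\partial w$, $w\in\W_0$, are pairwise at bounded distance.

By the coarse Helly property of quasiconvex subsets of a hyperbolic space \cite{CDV}, some point $o$ of the cusped space lies within a bounded distance $r$ of every $\hull(\partial w)$, $w\in\W_0$. Let $c$ satisfy Lemma \ref{lem:cusp} for all the sets $\partial w$. If $o$ has depth at most $c+r$, we are done by \eqref{eq:qc}. Otherwise, after a translation, there is $i$ such that $G_w\cap H_i$ is infinite for all $w\in\W_0$.

Given $w,w'\in\W_0$, choose $y\in\partial w$ and $y'\in\partial w'$ at bounded distance. Lemma \ref{lem:cusp} gives rays from $y$ and $y'$ to the fixed point of $H_i$ inside the respective hulls. They are at bounded Hausdorff distance, and the first contains a point of $H_i$. By \eqref{eq:qc}, this point is within a bounded distance $\mu$ of both $\partial w$ and $\partial w'$. Thus the sets
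\[I_w=\{h\in H_i: d(h,\partial w)\leqslant\mu\},\qquad w\in\W_0,\]
intersect pairwise. Each $I_w$ is $(G_w\cap H_i)$-finite, and only finitely many $\Z^{d_i}$-orbits of walls have $I_w\ne\emptyset$. So each $I_w$ is at bounded Hausdorff distance from a coset of a coordinate subgroup in $\Z^{d_i}$. Bounded $\ell^\infty$-neighbourhoods of these cosets are pairwise intersecting products of intervals. They therefore have a common point, which is the required element.
\end{proof}

\section{Cubulation with finite edge stabilizers}\label{sec:model}

\begin{definition}
A \emph{cubical model} for $G$ is a $\mathrm{CAT}(0)$ cube complex with a cocompact $G$-action whose edge stabilizers are finite and whose infinite vertex stabilizers are exactly the maximal parabolic subgroups.
\end{definition}

\begin{theorem}\label{thm:model}
If $G$ is virtually sparse special, it has a cubical model.
\end{theorem}

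\subsection{Unions of quasiconvex sets}
We begin with a coarse analogue of the convex combination theorem used in \cite{BC}. The \emph{intersection graph} of an indexed family of sets has a vertex for each member and an edge for each pair of members that meet.

\begin{lemma}\label{lem:chain}
Let $\mathcal A$ be a family of closed $\kappa$-quasiconvex subsets of a proper geodesic space with $\delta$-slim triangles. For an integer $D\geqslant1$, put $C=\kappa+2D\delta$ and $R=C+2D\delta$. Suppose that the intersection graph of $\mathcal A$ is connected, and that each of its geodesic paths has at most $D$ terms meeting any given closed $R$-ball. Then $\bigcup\mathcal A$ is $C$-quasiconvex.
\end{lemma}

\begin{proof}
Let $A_1,\dots,A_m$ be a geodesic path in the intersection graph, and let $x_0\in A_1$, $x_m\in A_m$ and $o\in[x_0,x_m]$. We show by induction on $m$ that $d(o,\bigcup A_j)\leqslant C$. This is clear for $m=1$.

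For $m>1$, choose $x_j\in A_j\cap A_{j+1}$ for $0<j<m$. The triangle $x_0x_1x_m$ and the inductive hypothesis give $d(o,\bigcup A_j)\leqslant C+\delta\leqslant R$. Call a term \emph{near} if it meets the closed $R$-ball about $o$. There are between $1$ and $D$ near terms. Divide the path into its near terms and its maximal subpaths without near terms. This gives at most $2D+1$ pieces, each with fewer than $m$ terms. To a piece $A_a,\dots,A_b$ associate a geodesic $[x_{a-1},x_b]$. These geodesics form a polygon with $[x_0,x_m]$, so one of them passes within $2D\delta$ of $o$. By induction, the corresponding piece comes within $2D\delta+C=R$ of $o$. It is therefore a single near term $A_j$, and $d(o,A_j)\leqslant2D\delta+\kappa=C$.
\end{proof}

\subsection{Random families of hyperplanes}
In this subsection and the next, $\Gamma$ is hyperbolic relative to free abelian subgroups $P_1,\dots,P_k$ of rank at least two. It acts freely on a $\mathrm{CAT}(0)$ cube complex $X$ with compact special quotient.

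\begin{lemma}\label{lem:poly}
Let $W$ be a hyperplane of $X$ and let $g\in\Gamma$ satisfy $gW\ne W$. There is an integer $s$ such that, for every large prime $p$, some $\Gamma'\lhd\Gamma$ of index at most $p^s$ has $W,gW,\dots,g^{p-1}W$ in distinct orbits.
\end{lemma}

\begin{proof}
Embed $\Gamma$ in a right-angled Artin group $\mathbb A$, and $X$ as a convex subcomplex of the universal cover of its Salvetti complex. The stabilizer in $\mathbb A$ of the hyperplane extending $W$ is conjugate to a standard subgroup, so it is the image of a retraction $\rho\colon\mathbb A\to\mathbb A$. Its intersection with $\Gamma$ is the stabilizer $\Gamma_W$. Hence $\rho(g)\neq g$.

Finitely generated torsion-free nilpotent groups embed in integral unitriangular groups. So there is a homomorphism $\pi\colon\mathbb A\to U_m(\Z)$ to such a group with $\pi(g)\neq\pi\rho(g)$. For large $p$, the same inequality holds for its reduction $\pi_p\colon\mathbb A\to U_m(\mathbb F_p)$. Let $\Gamma'=\Gamma\cap\ker\pi_p\cap\ker(\pi_p\rho)$, which has index at most $p^{m^2}$. If $g^aW\in\Gamma'g^bW$, then $g^{a-b}$ lies in $\Gamma'\Gamma_W$, where $\pi_p$ and $\pi_p\rho$ agree. Thus $\pi_p(g)^{a-b}=\pi_p\rho(g)^{a-b}$. In a finite $p$-group, taking $n$-th powers is injective when $p\nmid n$. So $p$ divides $a-b$.
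\end{proof}

A hyperplane that cuts an element of $P_i$ is dual to an edge of a fixed connected $P_i$-cocompact subgraph of $X$. Such hyperplanes therefore form finitely many $P_i$-orbits. Let $W_1,\dots,W_q$ represent these orbits, for all $i$, and let $h_j$ be an element of the relevant $P_i$ that is cut by $W_j$. A \emph{row} is a set
\[\{gh_j^nW_j:n\in\Z\},\qquad g\in\Gamma,\quad 1\leqslant j\leqslant q.\]
If $W$ cuts $h\in P_i$, then so does every $P_i$-translate of $W$, because $P_i$ is abelian. It follows that
\begin{equation}\label{eq:row}
\text{each parabolic element is cut by all the hyperplanes of some row.}
\end{equation}

Fix an equivariant map $\iota\colon X^{(0)}\to\Gamma$. For a hyperplane $W$, let $\Sigma_W$ be the image under $\iota$ of the vertex set of its carrier, and put $A_W=\hull(\Sigma_W)$ in the cusped space of $\Gamma$. The group $\Gamma_W$ acts cocompactly on the carrier, which is convex. So $\Gamma_W$ is relatively quasiconvex and $\Sigma_W$ is $\Gamma_W$-finite. For $g\in\Gamma$, let
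\[\B_r(g)=\{W: d(g,A_W)\leqslant r\}.\]
By \eqref{eq:qc} this set is finite. Its cardinality $m_r$ does not depend on $g$.

The point of the next proposition is that $D$ does not depend on $r$.

\begin{proposition}\label{prop:random}
There is an integer $D\geqslant3$ such that, for every $r$, there are a finite-index subgroup $\Gamma'\lhd\Gamma$ and a $\Gamma'$-invariant set $\V_0$ of hyperplanes with the following properties.
\begin{enumerate}
\item Distinct hyperplanes lie in distinct $\Gamma'$-orbits if they belong to a common $\B_r(g)$, or if they cross a common edge path of length $m_r+1$.
\item $|\V_0\cap\B_r(g)|<D$ for all $g\in\Gamma$.
\item Every row contains members of $\V_0$ from more than $m_r$ distinct $\Gamma'$-orbits.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:poly} to the pairs $(W_j,h_j)$ and intersect the resulting subgroups. We get $s\geqslant1$ such that, for every large prime $p$, there is $\Gamma(p)\lhd\Gamma$ of index at most $p^s$ for which every row meets at least $p$ orbits. Put $D=2s+1$.

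Now fix $r$ and write $m=m_r$. Condition (i) concerns finitely many $\Gamma$-orbits of pairs of hyperplanes. By Lemma \ref{lem:poly}, it holds for some $\Gamma_1\lhd\Gamma$ of finite index $a$. Let $\Gamma'=\Gamma_1\cap\Gamma(p)$, of index at most $ap^s$. Form $\V_0$ by selecting each $\Gamma'$-orbit of hyperplanes independently with probability $p^{-1/2}$.

It is enough to check (ii) for one $g$ in each coset of $\Gamma'$. By (i), the probability that (ii) fails is at most
\[ap^s\binom mDp^{-D/2}=a\binom mDp^{-1/2}.\]
There are at most $qap^s$ orbits of rows under $\Gamma'$. So the probability that (iii) fails is at most
\[qap^s\,(m+1)\,p^m\,(1-p^{-1/2})^{p-m}.\]
Both bounds tend to zero as $p\to\infty$.
\end{proof}

\subsection{Splittings over subgroups without parabolics}

\begin{proposition}\label{prop:trees}
Some finite-index subgroup $\Gamma'\leqslant\Gamma$ acts on finitely many trees so that:
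\begin{enumerate}
\item the edge stabilizers are relatively quasiconvex and contain no parabolic elements;
\item each parabolic element of $\Gamma'$ fixes a vertex in every tree;
\item each loxodromic element of $\Gamma'$ has unbounded orbits in at least one tree.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $D$ from Proposition \ref{prop:random}, and then $C$ and $R$ from Lemma \ref{lem:chain} with $\kappa=2\delta$. Let $c$ be an integer that satisfies Lemma \ref{lem:cusp} for all $\Sigma_W$ and is so large that $B_P(t)$ is convex for $t\geqslant c$. Put $r=c+2R+1$, and let $\Gamma'$ and $\V_0$ be given by Proposition \ref{prop:random}.

Call a $\Gamma'$-invariant set $\V$ of hyperplanes \emph{admissible} if it meets every row and $|\V\cap\B_r(g)|\leqslant D$ for all $g$. There are finitely many admissible sets, and we associate a tree to each.

\smallskip\noindent\emph{The tree.}
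Call the components of $\bigcup\V\subset X$ \emph{clusters}, and the components of its complement \emph{regions}. Let $T_\V$ be the bipartite graph that joins each region to the clusters meeting its closure. It is the nerve of the cover of $X$ by the regions and by disjoint regular neighbourhoods of the clusters. These open sets are connected and $X$ is simply connected, so $T_\V$ is a tree. The group $\Gamma'$ acts on it without inversions.

A region lies on one side of each member of $\V$. By \eqref{eq:row}, no parabolic element stabilizes a region, and so none stabilizes an edge of $T_\V$. For a maximal parabolic $P$, the group $P\cap\Gamma'$ is free abelian of rank at least two and acts with trivial edge stabilizers. It therefore fixes a vertex. This proves (ii).

\smallskip\noindent\emph{Quasiconvexity.}
The vertices in a region span a convex subcomplex of $X$. Since distinct regions are disjoint, the stabilizer of the region acts cocompactly on this subcomplex. So it is undistorted, and hence relatively quasiconvex.

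Let $Z$ be a cluster. We write $W\subset Z$ for the members of $\V$ that it contains. Let $\mathcal A_Z$ consist of the sets $A_W$ with $W\subset Z$, together with the horoballs $B_P(r)$ such that $\Gamma_W\cap P$ is infinite for some $W\subset Z$. Its intersection graph is connected, by Lemma \ref{lem:cusp} and because crossing hyperplanes have intersecting carriers. We check the other hypothesis of Lemma \ref{lem:chain} for the $R$-ball about a point $o$.

Suppose $o$ has depth less than $c+R$. Then the ball misses every $B_P(r)$ and lies within distance $r$ of some $g\in\Gamma$. So it meets at most $D$ members of $\mathcal A_Z$.

Otherwise the ball lies in some $B_P(c)$. If it meets any member of $\mathcal A_Z$, then Lemma \ref{lem:cusp} shows that $B_P(r)\in\mathcal A_Z$, and that every member meeting the ball also meets $B_P(r)$. A geodesic path in the intersection graph has at most $3\leqslant D$ such terms.

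Thus $\widehat Z=\bigcup\mathcal A_Z$ is $C$-quasiconvex. Let $Q$ be the stabilizer of $Z$ in $\Gamma'$. Since distinct clusters are disjoint, $\Sigma_Z=\bigcup_{W\subset Z}\Sigma_W$ is $Q$-finite. A point of $\hull(\Sigma_Z)$ of depth $0$ is within $C$ of $\widehat Z$. As $C<r$, it is within $C$ of a point of some $A_W$, $W\subset Z$, of depth at most $C$. By \eqref{eq:qc} it is at bounded distance from $\Sigma_W\subset\Sigma_Z$. So $Q$ is relatively quasiconvex. An edge stabilizer is the intersection of the stabilizers of a region and a cluster, and (i) follows.

\smallskip\noindent\emph{Loxodromic elements.}
Let $g\in\Gamma'$ be loxodromic, and let $\gamma$ be a geodesic line in the cusped space joining its two fixed points. The line cannot stay in one horoball, so it contains a vertex $x\in\Gamma$. By Proposition \ref{prop:random}(i), the hyperplanes crossing an axis of $g$ in $X$ lie in more than $m_r$ orbits of $\Gamma'$. So one of them, say $W$, is not in $\Gamma'\B_r(x)$. The set
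\[\V=(\V_0\cup\Gamma'W)\smallsetminus\Gamma'\B_r(x)\]
contains $W$ and is admissible, by Proposition \ref{prop:random}(ii) and (iii).

Since $W$ cuts $g$, the element $g$ stabilizes no region. Suppose it stabilizes a cluster $Z$. Then $\widehat Z$ is $g$-invariant and $C$-quasiconvex, so $\gamma$ lies in its $(C+2\delta)$-neighbourhood. But $C+2\delta<r$, and $x$ is at distance at least $r$ from every member of $\mathcal A_Z$. This contradiction shows that $g$ fixes no vertex of $T_\V$, which proves (iii).
\end{proof}

\subsection{Construction of the cubical model}

\begin{lemma}\label{lem:embed}
Let $G$ be virtually sparse special. Then a finite-index subgroup $G_0\leqslant G$ is an undistorted subgroup of a compact special group $\Gamma$ that is hyperbolic relative to free abelian groups of rank at least two. Moreover, an element of $G_0$ is parabolic in $\Gamma$ if and only if it is parabolic in $G$.
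\end{lemma}

\begin{proof}
Let $\Gamma$ be the amalgam in Theorem \ref{thm:cubes}(iv). It is hyperbolic relative to the $K_j'$ \cite[Theorem 0.1]{Dah}. By \cite[Theorem 1.1]{SW}, each inclusion $K_j'\leqslant\Gamma$ is induced by a local isometry from a compact cube complex $F_j$ to the cube complex of $\Gamma$. Attach $F_j\times S^1$ along a cylinder $F_j\times[0,1]$. This preserves non-positive curvature and replaces $K'_j$ by $K_j'\times\Z$. So we may assume that every $K_j'$ has rank at least two.

A path in the associated tree of spaces that leaves the vertex space of $G_0$ returns through the same edge space, which corresponds to a coset of some $K_j$. The group $K_j$ is undistorted in $K'_j$, and hence in $\Gamma$. So each excursion can be replaced by a path of comparable length in the vertex space, and $G_0$ is undistorted. An element of $G_0$ that is conjugate into some $K'_j$ fixes an edge of the Bass--Serre tree at the vertex of $G_0$. It is therefore conjugate in $G_0$ into an edge group. This gives the statement about parabolic elements. Finally, pass to a compact special subgroup of finite index in $\Gamma$, using Theorem \ref{thm:cubes}(i).
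\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Take $G_0\leqslant\Gamma$ from Lemma \ref{lem:embed}, and restrict the actions of Proposition \ref{prop:trees} to $G_1=G_0\cap\Gamma'$. The new edge stabilizers are intersections of two relatively quasiconvex subgroups of $\Gamma$. They are thus undistorted in $\Gamma$, hence in $G_1$, and so they are relatively quasiconvex in $G$. Apply Lemma \ref{lem:pull} to each tree, and let $\W$ be the set of $G$-translates of the resulting walls. No $G_w$ contains a parabolic element, so every $G_w\cap H_i$ is finite. By Lemma \ref{lem:cocompact}, $G$ acts cocompactly on the dual cube complex $Y$.

A loxodromic element has a power in $G_1$ with unbounded orbits in some tree. So it has unbounded orbits in $Y$. If $g$ is parabolic, then some power $g^m$ has all its conjugates in $G_1$, and these have bounded orbits in every tree. As $\W$ consists of finitely many translates of the families given by Lemma \ref{lem:pull}, the number of walls separating $1$ from $g^{mn}$ is bounded in $n$. So $g$ has bounded orbits in $Y$. Since a maximal parabolic subgroup $P$ is virtually a finite product of cyclic groups, it also has bounded orbits, and it fixes a point $v_P$.

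An edge stabilizer contains neither loxodromic nor parabolic elements, so it is finite. Consequently an infinite subgroup of $G$ fixes only vertices, and it fixes at most one, because fixed sets are convex. An infinite vertex stabilizer $G_v$ has no loxodromic elements, so it lies in some $P$. Then $v=v_P$ and $G_v=P$. Conversely, the stabilizer of each $v_P$ is infinite, and so it equals $P$.
\end{proof}

\section{Specialness of Dehn fillings}\label{sec:special}

Throughout this section, $G$ is only assumed to have a cubical model $Y$.

\subsection{Cubical models and Dehn filling}

\begin{lemma}\label{lem:Y}
The following hold.
\begin{enumerate}
\item An infinite subgroup of $G$ fixes at most one point of $Y$, and this point is a vertex.
\item A subgroup that acts cocompactly on a non-empty convex subcomplex of $Y$ is relatively quasiconvex.
\item Suppose that the $H_i$ are virtually cyclic and that $S\leqslant G$ is relatively quasiconvex. Then each compact subset of $Y$ lies in an $S$-invariant, $S$-cocompact convex subcomplex.
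\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because edge stabilizers are finite and fixed sets are convex. For (ii), note that $Y^{(1)}$ is a fine hyperbolic graph. This is clear if the action is proper. Otherwise, glue $Y^{(1)}$ to a fine hyperbolic graph for $G$ along the vertices with infinite stabilizer, and apply the arc attachment lemmas of \cite[\S2]{MW}. A subgroup acting cocompactly on a connected, quasi-isometrically embedded subgraph of such a graph is relatively quasiconvex \cite[\S1]{MW}. Part (iii) is the convex core theorem of Einstein--Groves \cite{EG22}. It applies to relatively geometric actions, and to relatively quasiconvex subgroups that meet each maximal parabolic subgroup in a finite or finite-index subgroup. The last condition is automatic here.
\end{proof}

The next lemma is a case of \cite[Corollary 6.6]{GM23}. For cubical models it has a short proof.

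\begin{lemma}\label{lem:quotient}
For sufficiently deep $N$, the complex $Y_N=\Lambda_N\backslash Y$ is a cubical model for $G_N$, and $\Lambda_N$ meets every finite cell stabilizer trivially. If moreover each $H_i/N_i$ is finite or virtually $\Z$, then $G_N$ is hyperbolic and virtually compact special.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:fill}, we may assume that $\Lambda_N$ meets the finite cell stabilizers trivially and that $\Lambda_N\cap H_i=N_i$. The group $H_i$ acts properly and cocompactly on the link $L_i$ of its fixed vertex, which is a locally finite flag complex. So only finitely many conjugacy classes in $H_i$ move some vertex of $L_i$ a combinatorial distance at most $3$. If $N_i$ avoids the non-trivial ones, then $N_i\backslash L_i$ is a flag simplicial complex. Hence $Y_N$ is non-positively curved. It is simply connected because $\Lambda_N$ is generated by elements with fixed points \cite{Arm}. Its cell stabilizers are the images of those of $Y$, so it is a cubical model. The last claim follows from Theorems \ref{thm:fill} and \ref{thm:cubes}(ii).
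\end{proof}

\subsection{Walls with a prescribed cusp direction}

\begin{proposition}\label{prop:wall}
Suppose that all $H_j$ are free abelian. Fix $i$ and an epimorphism $\phi\colon H_i\to\Z$. There is a quasiconvex wall $w$ such that:
\begin{enumerate}
\item for some $n_0$, the subsets $\{\phi\geqslant n_0\}$ and $\{\phi\leqslant-n_0\}$ of $H_i$ lie on opposite sides of $w$;
\item if $w'$ is a translate of $w$ and $G_{w'}\cap H_j$ is infinite, then either this group has finite index in $H_j$, or $j=i$ and it is commensurable with $\ker\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a family $N$ to which Lemma \ref{lem:quotient} applies, with $N_i$ of finite index in $\ker\phi$ and $N_j$ of finite index in $H_j$ for $j\ne i$. Let $\pi\colon G\to G_N$ be the quotient map. A finite-index subgroup of $G_N$ acts freely on a $\mathrm{CAT}(0)$ cube complex with compact special quotient. It contains an element of infinite order of $\pi(H_i)$, and this element generates a finite-index subgroup of $\pi(H_i)$. Take a hyperplane that cuts it. By Lemma \ref{lem:pull}, we obtain a quasiconvex wall $\bar w$ in $G_N$ whose preimage in $G$ satisfies (i). Let $\bar S$ be the stabilizer of $\bar w$, and put $\widetilde S=\pi^{-1}(\bar S)$. We will construct $w$ from one piece of the preimage of $\bar w$.

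Take the Cayley complex of a finite presentation of $G$ whose generators include a basis of $H_i$. Let $v\in Y$ be the vertex fixed by $H_i$. Extend $g\mapsto gv$ to an equivariant map $f$ from the Cayley graph to $Y^{(1)}$ that collapses the Cayley graph of $H_i$ to $v$. Let $\E$ be the set of edges whose endpoints have images on opposite sides of $\bar w$. It is $\widetilde S$-finite, and it is a cocycle modulo $2$. Let $\E^+$ be the union of the edges of $\E$ and the boundaries of the $2$-cells that contain one. This is an $\widetilde S$-cocompact subgraph. By Lemma \ref{lem:Y}(iii), the image of $f(\E^+)$ in $Y_N$ lies in an $\bar S$-cocompact convex subcomplex $\bar Z$.

The preimage of $\bar Z$ in $Y$ contains $v$, because $\E$ contains an edge of the Cayley graph of $H_i$. Let $Z$ be its component containing $v$. The links of $Z$ are preimages of full subcomplexes, so they are full in the links of $Y$. Thus $Z$ is connected and locally convex, and therefore convex. Let $S$ be the stabilizer of $Z$ in $\widetilde S$. Since $\widetilde S$ acts cocompactly on the preimage of $\bar Z$, the group $S$ acts cocompactly on $Z$. By Lemma \ref{lem:Y}(ii), it is relatively quasiconvex.

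The set $\E_0=\{e\in\E:f(e)\subset Z\}$ is $S$-finite, since an element of $\widetilde S$ that takes one of its edges to another preserves $Z$. If a $2$-cell contains an edge of $\E_0$, then $f$ maps its boundary into the preimage of $\bar Z$, and so into $Z$. On this boundary $\E_0$ and $\E$ agree. Hence $\E_0$ is a cocycle modulo $2$. As the Cayley complex is simply connected, $\E_0$ is the set of edges joining the two sides of a unique wall $w$. This wall is preserved by $S$, so it is quasiconvex. It satisfies (i) because $\E_0$ and $\E$ agree on the Cayley graph of $H_i$.

Finally, let $P$ be a maximal parabolic subgroup with $S\cap P$ infinite, and let $u$ be the vertex fixed by $P$. The group $S\cap P$ also fixes the projection of $u$ to $Z$, so $u\in Z$ by Lemma \ref{lem:Y}(i). The subgroup $\Lambda_N\cap P$ of $\widetilde S$ fixes $u$. It therefore preserves $Z$ and lies in $S$. After conjugating, we see that $G_{w'}\cap H_j$ contains $N_j$ whenever it is infinite. This gives (ii).
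\end{proof}

\begin{theorem}\label{thm:compact}
If $G$ has a cubical model, it is virtually compact special.
\end{theorem}

\begin{proof}
Choose a deep family $N$ with each $N_i$ free abelian and of finite index in $H_i$. By Lemma \ref{lem:quotient}, $G_N$ has a torsion-free subgroup of finite index. In its preimage in $G$, every cell stabilizer is trivial or conjugate in $G$ to some $N_i$. Finite subgroups fix points of $Y$. So, after replacing $G$ by this preimage, we may assume that $G$ is torsion-free and that $H_i=\Z^{d_i}$.

The hyperplane stabilizers of $Y$ act cocompactly on the carriers, so they are relatively quasiconvex. They contain no parabolic elements: such an element would fix both a vertex and the projection of that vertex to the hyperplane. Let $\W$ consist of the walls that Lemma \ref{lem:pull} produces from $Y$, together with the translates of the walls given by Proposition \ref{prop:wall} for all $i$ and all coordinate projections $\phi\colon\Z^{d_i}\to\Z$. By Lemma \ref{lem:cocompact}, $G$ acts cocompactly on the dual cube complex $X$.

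A loxodromic element has unbounded orbits in $Y$, and hence in $X$. Let $1\neq h\in H_i$. Choose a coordinate $\phi$ with $\phi(h)\ne0$, and let $w$ and $n_0$ be as in Proposition \ref{prop:wall}. By part (i) of that proposition, no non-trivial power of $h$ preserves $w$, and the walls $h^mw$ with $n_0\leqslant m\leqslant n-n_0$ separate $1$ from $h^n$. So parabolic elements also have unbounded orbits in $X$. Thus $G$ acts freely on $X$ and is compact cubical. Now apply Theorem \ref{thm:cubes}(i).
\end{proof}

\begin{corollary}\label{cor:special}
If $G$ is virtually sparse special, then $G_N$ is virtually compact special for every sufficiently deep family $N$, including the trivial family.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:model}, Lemma \ref{lem:quotient} and Theorem \ref{thm:compact}.
\end{proof}

\section{$L^2$-Betti numbers}\label{sec:betti}

\begin{theorem}\label{thm:betti}
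Let $G$ be a finitely generated virtually sparse special group that is hyperbolic relative to a finite family $\{H_i\}$ of virtually abelian subgroups. Let $A$ be a matrix over $\Q G$. The equalities
\[\rk_{G_N}A=\rk_GA\qquad\text{and}\qquad b^{(2)}_*(G_N)=b_*^{(2)}(G)\]
hold in each of the following cases.
\begin{enumerate}
\item An integer $t\geqslant1$ is fixed, $N$ is sufficiently deep, and the finite subgroups of each $H_i/N_i$ have order at most $t$.
\item The $H_i$ are free abelian, and $N_i\cap\langle h\rangle=\{1\}$ for all $i$ and all $h$ in certain finite sets $\mathcal F_i\subset H_i$, which depend only on $G$, $\{H_i\}$ and $A$.
\end{enumerate}
\end{theorem}

Fix a cubical model $Y$ for $G$. In this section, all families avoid a fixed finite set for which Theorem \ref{thm:fill} and Lemma \ref{lem:quotient} hold.

\subsection{A central extension}
In this subsection the $H_i$ are free abelian. Let $N$ and $M$ be families such that $N_i$ is a finite-index subgroup of $M_i$, and let $Z$ be the finite abelian group $\bigoplus_iM_i/N_i$. By the Cohen--Lyndon property, there is an epimorphism
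\[\theta\colon\Lambda_M\to Z,\qquad\theta(tmt^{-1})=mN_i\quad(t\in T_i,\ m\in M_i).\]
It is invariant under conjugation by $G$. Indeed, for $g\in G$ and $t\in T_i$, write $gt=\lambda t'h$ with $\lambda\in\Lambda_M$, $t'\in T_i$ and $h\in H_i$. Since $h$ commutes with $m$, we have $g(tmt^{-1})g^{-1}=\lambda(t'mt'^{-1})\lambda^{-1}$.

Put $E=E(N,M)=G/\ker\theta$. This is a quotient of $G_N$, and there is a central extension
\[1\to Z\to E\to G_M\to1.\]
The group $E$ is hyperbolic relative to the preimages of the $H_i/M_i$, which are virtually abelian, and $Y_M$ is a cubical model for it. So $E$ is virtually compact special, by Theorem \ref{thm:compact}.

\begin{proposition}\label{prop:central}
For every matrix $A$ over $\Q G$, we have $\rk_{G_N}A\geqslant\rk_EA$.
\end{proposition}

\begin{proof}
Suppose first that all $H_i/M_i$ are finite, so that $E$ is hyperbolic. Let $\Phi=\ker(G_N\to E)$. By Lemma \ref{lem:mono}, it suffices to find a compact special normal subgroup of finite index in $G_N$ that contains $\Phi$.

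The cell stabilizers of $\Lambda_M/\Lambda_N$ in $Y_N$ are trivial or conjugate to some $M_i/N_i$, and these inject into $Z$. So $\Phi$ acts freely on $Y_N$. The group $E$ acts properly and cocompactly on the non-positively curved cube complex $\widehat Y=\Phi\backslash Y_N$. The map $\widehat Y\to Z\backslash\widehat Y=Y_M$ is a covering away from the vertices.

We claim that $\widehat Y$ is special. Hyperplanes of $Y_M$ are simply connected and avoid the vertices. So each hyperplane of $\widehat Y$ maps homeomorphically onto a hyperplane of $Y_M$. It is therefore embedded and two-sided, and it does not self-osculate. Now let $e,e'$ be edges at a common vertex of $\widehat Y$, dual to crossing hyperplanes $W,W'$. Since $Y_M$ is $\mathrm{CAT}(0)$, the images of $e$ and $e'$ span a square $\sigma$, and the images of $W$ and $W'$ have connected intersection. Lift a path in this intersection, starting at a point of $W\cap W'$ and ending over the centre of $\sigma$. This gives a lift of $\sigma$ that is crossed by both $W$ and $W'$. Its edges over the images of $e$ and $e'$ are dual to $W$ and $W'$, so they are $e$ and $e'$. Thus $e$ and $e'$ span a square, and there is no inter-osculation.

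We pass to a compact quotient by the separability argument of Haglund--Wise \cite{HW}. Up to the action of $E$, there are finitely many pairs of hyperplanes $W,W'$ of $\widehat Y$, possibly equal, whose carriers meet. For each such pair consider the subsets
\[\{g:gW=W'\},\quad\{g:gW\text{ crosses }W'\},\quad\{g:gW=W\text{ with its sides exchanged}\}\]
of $E$. The hyperplane stabilizers are quasiconvex, as they have finite index in hyperplane stabilizers for $Y_M$. The first two sets are finite unions of double cosets $E_{W'}gE_W$, and the third is empty or a coset of an index-two subgroup of $E_W$. By Theorem \ref{thm:cubes}(iii), they are all closed in the profinite topology. Choose a torsion-free $E_1\lhd E$ of finite index that avoids those of these sets that do not contain $1$. In $E_1\backslash\widehat Y$, the hyperplanes are then two-sided, and two edges at a vertex are dual to equal or crossing hyperplanes only if the same is true of their lifts at a vertex of $\widehat Y$. Hence $E_1\backslash\widehat Y$ is compact and special. Its fundamental group is the preimage of $E_1$ in $G_N$, which contains $\Phi$. This proves the first case.

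In general, choose $K_i\leqslant H_i$ so that $K_i\cap M_i$ is trivial and $M_i\oplus K_i$ has finite index in $H_i$. Put $N^n_i=N_i\oplus nK_i$ and $M^n_i=M_i\oplus nK_i$. For large $n$, these families avoid our fixed finite set, and the first case gives
\begin{equation}\label{eq:n}
\rk_{G_{N^n}}A\geqslant\rk_{E(N^n,M^n)}A.
\end{equation}
By Theorem \ref{thm:fill} for $G_N$ and $G_M$, each non-trivial element of $G_N$ survives in $G_{N^n}$ for large $n$, and likewise for $G_M\to G_{M^n}$. We have $M^n_i/N_i^n=M_i/N_i$, and the homomorphism $\Lambda_{M^n}\to Z$ extends $\theta$, since both are conjugation invariant and they agree on the $M_i$. So $E(N^n,M^n)$ is a quotient of $E$ into which $Z$ injects. Hence each non-trivial element of $E$ survives in it for large $n$. Let $n\to\infty$ in \eqref{eq:n}, using Theorem \ref{thm:rank}(ii) for $G_N$ and for $E$.
\end{proof}

\begin{proposition}\label{prop:lower}
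For every matrix $A$ over $\Q G$, there are finite sets $\mathcal F_i\subset H_i\smallsetminus\{1\}$ such that $\rk_{G_N}A\geqslant\rk_GA$ whenever $N_i\cap\langle h\rangle=\{1\}$ for all $i$ and all $h\in\mathcal F_i$.
\end{proposition}

\begin{proof}
Let $L$ be the least common multiple of the orders of the finite cell stabilizers of $Y$. Let $\alpha>0$ bound the norm of $AA^*$ in all unitary representations of $G$, and put $B=I-(I-AA^*/\alpha)^n$. In every unitary representation, $B$ increases to the support projection of $AA^*$ as $n\to\infty$. Fix $n$ such that the von Neumann trace satisfies
\[\tr_GB>\rk_GA-1/L.\]
Choose the $\mathcal F_i$ so that every family $M$ avoiding them satisfies Theorem \ref{thm:fill} and Lemma \ref{lem:quotient}, and so that $\Lambda_M$ contains no non-trivial element of the support of $B$.

Let $N$ be as in the statement, and let $M_i/N_i$ be the torsion subgroup of $H_i/N_i$. The hypothesis says precisely that $M_i$ avoids $\mathcal F_i$. Finite subgroups of $G$ and $G_M$ fix points of $Y$ and $Y_M$, and the groups $H_i$ and $H_i/M_i$ are torsion-free. So these finite subgroups have order dividing $L$, and those of $E=E(N,M)$ have order dividing $L|Z|$.

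For a character $\chi$ of $Z$, let $e_\chi=\frac1{|Z|}\sum_{z\in Z}\overline{\chi(z)}z$. These are orthogonal central projections in $\overline\Q E$ with sum $1$. The only element of the support of $B$ that can map into $Z$ is the identity. Therefore
\[\rk_E(e_\chi A)\geqslant\tr_E(e_\chi B)=\frac{\tr_GB}{|Z|}>\frac{\rk_GA}{|Z|}-\frac1{L|Z|}.\]
By Theorem \ref{thm:rank}(i), both $\rk_E(e_\chi A)$ and $\rk_GA/|Z|$ lie in $\frac1{L|Z|}\Z$. Hence $\rk_E(e_\chi A)\geqslant\rk_GA/|Z|$. Summing over the $|Z|$ characters gives $\rk_EA\geqslant\rk_GA$, and Proposition \ref{prop:central} finishes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
\emph{Ranks in case (i).} Let $t'\geqslant t$ bound the orders of the finite subgroups of $G$. A finite subgroup of $G_N$ fixes a point of $Y_N$, so its order is also at most $t'$. By Corollary \ref{cor:special} and Theorem \ref{thm:rank}(i), both $\rk_GA$ and $\rk_{G_N}A$ lie in $\frac1{t'!}\Z$. By Theorems \ref{thm:fill} and \ref{thm:rank}(ii), they differ by less than $1/t'!$ when $N$ is sufficiently deep. So they are equal.

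\smallskip\noindent\emph{Ranks in case (ii).} Let $G_0\lhd G$ be compact special and of finite index, and put $F=G/G_0$. Write the rational regular representation of $F$ as $1\oplus\sigma$. Let $A^\sigma$ be the matrix obtained from $A$ by replacing each group element $g$ by the block $\sigma(g)g$. For every $\Lambda\lhd G$, the group $G/(\Lambda\cap G_0)$ embeds diagonally in $G/\Lambda\times F$. Inducing to this product and then restricting to $G/\Lambda$ gives
\[\rk_{G/\Lambda}A+\rk_{G/\Lambda}A^\sigma=|F|\cdot\rk_{G/(\Lambda\cap G_0)}A.\]
The group $G/(\Lambda_N\cap G_0)\leqslant G_N\times F$ is residually finite. Comparing the cases $\Lambda=\Lambda_N$ and $\Lambda=\{1\}$ by Lemma \ref{lem:mono}, we get
\[\rk_{G_N}A+\rk_{G_N}A^\sigma\leqslant\rk_GA+\rk_GA^\sigma.\]
Choose the $\mathcal F_i$ so that Proposition \ref{prop:lower} applies to both $A$ and $A^\sigma$. Then each term on the left is at least the corresponding term on the right. Hence $\rk_{G_N}A=\rk_GA$.

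\smallskip\noindent\emph{Betti numbers.} We may assume that every $H_i/N_i$ is infinite. In case (i), this holds once $t+1$ elements of $H_i$ have distinct images. In case (ii), it holds once $\mathcal F_i$ contains a non-trivial element.

Subdivide $Y$ barycentrically, and let $V$ be the set of vertices with infinite stabilizer. Infinite virtually abelian groups have vanishing $L^2$-Betti numbers. So, by \cite[Theorem 6.54]{Luck},
\[b^{(2)}_*(G)=b_*^{(2)}(Y;G)=b^{(2)}_*(Y,V;G).\]
The same holds for $G_N$ and the pair $(Y_N,\Lambda_N\backslash V)$. The chain complex $C_*=C_*(Y,V;\Q)$ is a finite complex of finitely generated projective $\Q G$-modules, and that of $(Y_N,\Lambda_N\backslash V)$ is $\Q G_N\otimes_{\Q G}C_*$. Represent $C_n$ by an idempotent matrix $P_n$. Represent the boundary map on $C_n$, extended by zero on the complementary summand, by a matrix $A_n$. For $Q=G$ and for $Q=G_N$ we then have
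\[b_n^{(2)}(Q)=\rk_QP_n-\rk_QA_n-\rk_QA_{n+1}.\]
It remains to apply the equality of ranks to these finitely many matrices.
\end{proof}

\begin{remark}\label{rem:va}
For general virtually abelian $H_i$, the proof of Theorem \ref{thm:compact} gives a finite-index subgroup $G_0\lhd G$ such that each $K_i=G_0\cap H_i$ is free abelian. If $N_i\leqslant K_i$ for all $i$, then $G_0/\Lambda_N$ is the Dehn filling of $G_0$ along finitely many conjugates of the $N_i$, and it has index $[G:G_0]$ in $G_N$ \cite[Lemma 2.16]{PS}. Applying Theorem \ref{thm:betti}(ii) to $G_0$, we find that $b^{(2)}_*(G_N)=b^{(2)}_*(G)$ whenever each $N_i$ lies in $K_i$ and meets finitely many given cyclic subgroups trivially.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Algebraic fibering}
A group \emph{virtually $FP_k(\Q)$-fibers} if some finite-index subgroup maps onto $\Z$ with kernel of type $FP_k(\Q)$. The following was proved in \cite[Corollary 7.3]{PS} for fillings with $N_i\leqslant K_i$ and $K_i/N_i\cong\Z$.

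\begin{corollary}\label{cor:fiber}
Let $G$ and $N$ be as in either case of Theorem \ref{thm:betti}, and let $k\geqslant1$. Then $G_N$ virtually $FP_k(\Q)$-fibers if and only if $G$ does.
\end{corollary}

\begin{proof}
Both groups are virtually compact special, so they are virtually RFRS and of type $F_\infty$ \cite[Proposition 4.12]{PS}. By \cite{Kie,Fis}, such a group virtually $FP_k(\Q)$-fibers if and only if its $L^2$-Betti numbers vanish in degrees at most $k$.
\end{proof}

\subsection{Arithmetic lattices}

\begin{corollary}\label{cor:lattice}
Let $G<SO(n,1)$ be a non-uniform arithmetic lattice. Then $G$ has a cubical model, and $G$ and all its sufficiently deep Dehn fillings are virtually compact special. In particular, these fillings are residually finite and satisfy the Atiyah Conjecture.
\end{corollary}

\begin{proof}
The group $G$ is virtually sparse special by Bergeron--Wise \cite{BW}; see \cite[Theorem 7.4]{PS}. Apply Theorem \ref{thm:model} and Corollary \ref{cor:special}.
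\end{proof}

\subsection{Einstein manifolds}
Let $M$ be a finite-volume hyperbolic $n$-manifold with torus cusps. A \emph{slope} is a primitive element of a cusp group, up to sign. A \emph{manifold filling} $\overline M$ is obtained by truncating the cusps and attaching copies of $D^2\times(S^1)^{n-2}$ so that $\partial D^2$ represents a chosen slope in each. For $n\geqslant4$ and long slopes, these are the Einstein manifolds of Anderson \cite{And}.

\begin{corollary}\label{cor:singer}
Suppose that $M$ is arithmetic and $n\geqslant3$. After excluding finitely many slopes on each cusp, every manifold filling $\overline M$ is aspherical, $\pi_1(\overline M)$ is virtually compact special, and
\[b_j^{(2)}(\pi_1(\overline M))=\begin{cases}|\chi(M)|&\text{if }j=n/2,\\0&\text{otherwise.}\end{cases}\]
In particular, $\overline M$ satisfies the Singer Conjecture.
\end{corollary}

\begin{proof}
The group $\pi_1(\overline M)$ is the Dehn filling of $\pi_1(M)$ along the cyclic groups generated by the slopes, and its peripheral subgroups $\Z^{n-2}$ are torsion-free. Each non-trivial element of a cusp group is a multiple of only one slope. So excluding finitely many slopes makes the filling as deep as we wish. Asphericity then follows from \cite[Theorem 2.7]{FM}. The displayed formula holds for $\pi_1(M)$; see \cite[Theorem 7.5]{PS}. Now apply Corollary \ref{cor:lattice} and Theorem \ref{thm:betti}(i) with $t=1$.
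\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

\bibitem{AGM} I.~Agol, D.~Groves and J.~F.~Manning, \emph{An alternate proof of Wise's Malnormal Special Quotient Theorem}, Forum Math. Pi 4 (2016).

\bibitem{And} M.~T.~Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).

\bibitem{Arm} M.~A.~Armstrong, \emph{On the fundamental group of an orbit space}, Proc. Cambridge Philos. Soc. 61 (1965).

\bibitem{AOS} G.~Avramidi, B.~Okun and K.~Schreve, \emph{$L^2$-Betti numbers of branched covers of hyperbolic manifolds}, arXiv:2412.09508.

\bibitem{BC} M.~Baker and D.~Cooper, \emph{Finite-volume hyperbolic $3$-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. 15 (2015).

\bibitem{BW} N.~Bergeron and D.~T.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).

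\bibitem{CDV} V.~Chepoi, F.~F.~Dragan and Y.~Vax\`es, \emph{Core congestion is inherent in hyperbolic networks}, Proc. 28th ACM--SIAM Symposium on Discrete Algorithms (2017).

\bibitem{CF} D.~Cooper and D.~Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic $3$-manifolds}, Geom. Topol. 23 (2019).

\bibitem{Dah} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).

\bibitem{DK} G.~Duchamp and D.~Krob, \emph{The lower central series of the free partially commutative group}, Semigroup Forum 45 (1992).

\bibitem{EG20} E.~Einstein and D.~Groves, \emph{Relative cubulations and groups with a $2$-sphere boundary}, Compos. Math. 156 (2020).

\bibitem{EG22} E.~Einstein and D.~Groves, \emph{Relatively geometric actions on $\mathrm{CAT}(0)$ cube complexes}, J. Lond. Math. Soc. 105 (2022); arXiv:2010.14441.

\bibitem{Fis} S.~P.~Fisher, \emph{Improved algebraic fibrings}, Compos. Math. 160 (2024).

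\bibitem{FM} K.~Fujiwara and J.~F.~Manning, \emph{$\mathrm{CAT}(0)$ and $\mathrm{CAT}(-1)$ fillings of hyperbolic manifolds}, J. Differential Geom. 85 (2010).

\bibitem{GM08} D.~Groves and J.~F.~Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

\bibitem{GM22} D.~Groves and J.~F.~Manning, \emph{Specializing cubulated relatively hyperbolic groups}, J. Topol. 15 (2022); arXiv:2008.13677.

\bibitem{GM23} D.~Groves and J.~F.~Manning, \emph{Hyperbolic groups acting improperly}, Geom. Topol. 27 (2023); arXiv:1808.02325.

\bibitem{Hag} F.~Haglund, \emph{Isometries of $\mathrm{CAT}(0)$ cube complexes are semi-simple}, Ann. Math. Qu\'e. 47 (2023).

\bibitem{HW} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{Hru} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

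\bibitem{HrW} G.~C.~Hruska and D.~T.~Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014).

\bibitem{Jai} A.~Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. 29 (2019).

\bibitem{JL} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).

\bibitem{Kie} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Luck94} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{Luck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{MW} E.~Mart\'inez-Pedroza and D.~T.~Wise, \emph{Relative quasiconvexity using fine hyperbolic graphs}, Algebr. Geom. Topol. 11 (2011).

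\bibitem{MZ} J.~D.~Masters and X.~Zhang, \emph{Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. 12 (2008).

\bibitem{Min} A.~Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006).

\bibitem{OAI} OpenAI, \emph{The Singer conjecture in dimension four}, preprint (2026), github.com/openai/math.

\bibitem{Rey} E.~Oreg\'on-Reyes, \emph{On cubulated relatively hyperbolic groups}, Geom. Topol. 27 (2023).

\bibitem{Osin} D.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem{PS} N.~Petrosyan and B.~Sun, \emph{$L^2$-Betti numbers of Dehn fillings}, arXiv:2412.16090.

\bibitem{Sag} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem{SW} M.~Sageev and D.~T.~Wise, \emph{Cores for quasiconvex actions}, Proc. Amer. Math. Soc. 143 (2015).

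\bibitem{Sch} K.~Schreve, \emph{The strong Atiyah conjecture for virtually cocompact special groups}, Math. Ann. 359 (2014).

\bibitem{Sun} B.~Sun, \emph{Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems}, J. Algebra 542 (2020).

\bibitem{Wise} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
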